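\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\cat}{{}^\frown}
\renewcommand{\models}{\vDash}
\def\k{\kappa}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\d{\delta}
\def\l{\lambda}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newenvironment{proof}{{\it Proof.}}{\nopagebreak\mbox{}{\hfill$\square$}\par\bigskip}

\title{Infinite exponent partition relations at all regular cardinals below $\Theta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

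\begin{document}
\maketitle

\begin{abstract}
Assuming $AD+V=L(\bR)$, we show that every uncountable regular cardinal $\k<\Theta$ satisfies $\k\rightarrow(\k)^\theta_\d$ for all $\theta<\omega_1$ and $\d<\k$. If $\k>\omega_1$, then one homogeneous set serves all countable exponents. We also prove the polarized relation for every countable set of such cardinals.
\end{abstract}

Steel proved that under $AD+V=L(\bR)$ every uncountable regular cardinal below $\Theta$ is measurable (\cite{Steel}). In the classical theory of $AD$, measurability is usually a consequence of an infinite exponent partition relation. This raises the problem of whether such relations also hold at every uncountable regular cardinal below $\Theta$. Recall that $\k\rightarrow(\k)^\theta_\d$ says that every $F:[\k]^\theta\rightarrow\d$ is constant on $[H]^\theta$ for some $H\subseteq\k$ of size $\k$, where $[H]^\theta$ is the set of increasing $\theta$-sequences from $H$.

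Earlier results of this kind concern cardinals that have a descriptive set theoretic representation. Martin obtained all countable exponents at the ordinals of $\Pi^1_1$-like pointclasses (see \cite{Jackson}). Kleinberg obtained them at normal ultrapowers of strong partition cardinals (\cite{Kleinberg}), and Kechris, Kleinberg, Moschovakis and Woodin showed that the strong partition cardinals are cofinal in $\Theta$ (\cite{KKMW}). Jackson determined the exact exponents of the regular cardinals below the supremum of the projective ordinals (\cite{JacksonWeak}). Polarized relations were proved by Apter, Henle and Jackson for regular cardinals below $\aleph_{\omega_1}$ (\cite{AHJ}), and by Apter, Jackson and L\"owe for certain triples $(\k,\k^+,\k^{++})$ (\cite{AJL}). The theorems of Jackson, Ketchersid, Schlutzenberg and Woodin (\cite{JKSW}) cover all uncountable cardinals below $\Theta$, but have finite exponents. To our knowledge, even $\k\rightarrow(\k)^\omega_2$ was open for a general regular $\k<\Theta$.

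Here we solve the problem for all countable exponents (Theorem~\ref{main}). In Sargsyan's proof of Becker's theorem (\cite{Sargsyan}), passing to a small generic extension of $L[S,d]$ does not change which ordinals are coded over the model. We use a similar, coarser invariance in two auxiliary steps. Together with the cone measure on $S$-degrees, it lets us describe partitions by infinitary sentences. Together with the coding lemma, used as in Sargsyan's proof of $\omega_2$-completeness, it lets us combine $\omega_1$ homogeneous sets. The main new step is Theorem~\ref{tame}, which says that on a suitable club every ordinal definable property of a countable sequence is decided by finitely many ordinals. Chan, Jackson and Trang derived continuity properties of this sort from partition relations (\cite{CJT}). We argue in the opposite direction.

\section{Ordinals coded in generic extensions}

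Our background theory is $ZF+AD+V=L(\bR)$. Thus $DC$ holds (\cite{Kechris}), $\Theta$ is regular, every set is $\OD_x$ for some real $x$, and every wellorderable set of reals is countable. We use the coding lemma and Martin's cone theorem freely (see \cite{Jackson, Chan}).

An \textit{$\omega$-club} in a regular $\k>\omega$ is an unbounded set of ordinals of cofinality $\omega$ that is closed under suprema of increasing $\omega$-sequences. Let $W_\k$ be the filter generated by the $\omega$-clubs. A \textit{code} for $A\subseteq\bR^n$ is a pair $(S,\phi)$, with $S$ a set of ordinals, such that $y\in A$ if and only if $L[S,y]\models\phi[S,y]$. We quote three theorems.
\begin{enumerate}
\item[(A)] (Steel, \cite[Theorem 8.27]{Steel}) If $\k<\Theta$ is regular and uncountable, then $W_\k$ is a $\k$-complete normal ultrafilter.
\item[(B)] (Steel, \cite[Theorem 8.26]{Steel}) If $\l<\Theta$ is an infinite cardinal, then every wellorderable family of subsets of $\l$ has size at most $\l$.
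\item[(C)] (Woodin, see \cite{Chan}) For every real $x$, every $\OD_x$ subset of $\bR^n$ has a code in $\HOD_x$.
\end{enumerate}

Let $c:\bR\rightarrow\Ord$. An inner model $M$ of $ZFC$ \textit{captures} $c$ if it contains a code for the relation $c(y)=c(z)$. We use the code to interpret this relation in the forcing language of $M$. Suppose $\bP\in M$ is a poset that is countable in $V$, and $\tau\in M$ is a $\bP$-name for a real. Call $p\in\bP$ \textit{stable} if $(p,p)$ forces $c(\tau_{\rm left})=c(\tau_{\rm right})$ in $\bP\times\bP$. The set of stable conditions belongs to $M$. The next lemma takes the place of the generic comparisons of \cite{Sargsyan}. Its proof is the usual mutual genericity argument, as in Hjorth's \cite{Hjorth}.

\begin{lemma}\label{stable}
The stable conditions are dense. If $p$ is stable, then $c(\tau_g)$ is the same for all $M$-generic $g$ containing $p$.
\end{lemma}
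\begin{proof}
An inner model of $ZFC$ has only countably many subsets of $\bP$ or of $\bP\times\bP$, so all the generics below exist in $V$.

Suppose $(p,q)$ forces $c(\tau_{\rm left})=c(\tau_{\rm right})$, and let $g,g'$ be $M$-generic filters containing $p$. Pick $h$ containing $q$ that is generic over both $M[g]$ and $M[g']$. Then $c(\tau_g)=c(\tau_h)=c(\tau_{g'})$. Taking $q=p$ gives the second assertion. For arbitrary $q$, the argument shows that $p$ is stable.

So if no condition below $r$ is stable, then $(r,r)$ forces $c(\tau_{\rm left})\neq c(\tau_{\rm right})$. Build a family $(g_a:a\in2^\omega)$ of pairwise mutually $M$-generic filters containing $r$. Then $a\mapsto c(\tau_{g_a})$ injects $2^\omega$ into the ordinals, a contradiction.
\end{proof}

We call the common ordinal $c(\tau_g)$ the \textit{value} of $p$. Let $B_M(c)$ be the set of all $c(y)$ such that $y\in\bR\cap M[g]$ for some infinite $\xi<\omega_1$ and some $M$-generic $g\subseteq Coll(\omega,\xi)$. This is our version of the set $B_d$ of \cite{Sargsyan}.

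\begin{corollary}\label{small}
If $M$ captures $c$, then $|B_M(c)|\leq\omega_1$.
\end{corollary}
\begin{proof}
By Lemma~\ref{stable}, each member of $B_M(c)$ is determined by a triple $(\xi,\tau,p)$, where $\tau\in M$ is a nice $Coll(\omega,\xi)$-name for a real and $p$ is stable. There are countably many triples for each $\xi$, and $M$ wellorders the set of all of them.
\end{proof}

\begin{proposition}\label{choice}
Suppose $\k$ is regular and $\omega_1<\k<\Theta$. For $\xi<\omega_1$, let $\mathcal A_\xi$ be a nonempty set of $\omega$-clubs in $\k$. Then there is an $\omega$-club $C$ such that for every $\xi<\omega_1$, $C$ is contained in a member of $\mathcal A_\xi$.
\end{proposition}
\begin{proof}
By the coding lemma there is a surjection $y\mapsto C_y$ from $\bR$ onto the set of $\omega$-clubs in $\k$. Let $WO$ be the set of codes for countable ordinals. By the coding lemma again, there are a real $x$ and a $\Sigma^1_2(x)$ set $D\subseteq WO\times\bR$ such that for all $w\in WO$,
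\[
\emptyset\neq D_w\subseteq\{y:C_y\in\mathcal A_{|w|}\}.
\]
Increasing $x$, we may assume that $y\mapsto C_y$ is $\OD_x$. Let $M=\HOD_x$.

For $\a<\k$, let $c_\a(y)$ be the least element of $C_y$ above $\a$. By (C), $M$ captures each $c_\a$. So $h(\a)=\sup B_M(c_\a)$ is less than $\k$, by Corollary~\ref{small}. Let $C$ be the set of closure points of $h$ of cofinality $\omega$.

Fix $\xi<\omega_1$, and let $g\subseteq Coll(\omega,\omega+\xi)$ be $M$-generic. Then $M[g]$ has a code $w$ for $\xi$, and by Shoenfield absoluteness it has some $y\in D_w$. If $\a<\g\in C$, then $\a<c_\a(y)\leq h(\a)<\g$. Hence every $\g\in C$ is a limit point of $C_y$, and so $C\subseteq C_y\in\mathcal A_\xi$.
\end{proof}

Fix an infinite $\theta<\omega_1$. A \textit{sentence} is built from the atomic sentences ``$\dot f(i)=\xi$'', for $i<\theta$ and $\xi\in\Ord$, by negations and wellordered disjunctions $\bigvee_{\iota<\eta}\phi_\iota$. For $f:\theta\rightarrow\Ord$, the relation $f\models\psi$ has the obvious meaning. The following extension of (C) is not new (compare the use of $\infty$-Borel subsets of $\l^\omega$ in \cite{GS}). We prove it in the form we need.

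\begin{proposition}\label{sentences}
Suppose $x$ is a real, $\theta$ is countable in $L[x]$, and $c:\bR\rightarrow\l$ is an $\OD_x$ surjection. Then for every $\OD_x$ set $A\subseteq\l^\theta$ there is a sentence $\psi\in\HOD_x$ such that $A=\{f\in\l^\theta:f\models\psi\}$.
\end{proposition}
\begin{proof}
Using a bijection in $L[x]$, we may assume $\theta=\omega$. Let
\[
A^*=\{y\in\bR:(c((y)_n):n<\omega)\in A\}.
\]
By (C), fix a set of ordinals $S\in\HOD_x$ that, with suitable formulas, codes both $A^*$ and the relation $c(y)=c(z)$. Two reals $y,z$ have the same $S$-degree if $L[S,y]=L[S,z]$. The cone filter on the $S$-degrees is a countably complete ultrafilter.

For an $S$-degree $d$, let $\bP_d$ be the Vop\v enka algebra of nonempty $\OD_S$ sets of reals of $L[S,d]$, canonically copied onto an ordinal. Let $\tau_d$ be the name for its generic real, and let $T_d$ be a set of ordinals canonically coding $(S,\bP_d,\tau_d)$. Then $L[T_d]$ captures $c$, and $\bP_d$ is countable in $V$. By Vop\v enka's theorem, every real of $L[S,d]$ is $(\tau_d)_g$ for some $L[T_d]$-generic $g$. So by Lemma~\ref{stable}, every $\b\in c[\bR\cap L[S,d]]$ is the value of a stable condition. Let $p_d(\b)$ be the least such condition, and set $p_d(\b)=0$ for the other $\b<\l$.

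Fix $f\in\l^\omega$. For a cone of $d$, the range of $f$ is contained in $c[\bR\cap L[S,d]]$. For such $d$, force over $L[T_d,p_d\circ f]$ with the finite support product whose $n$th factor is $\bP_d$ below $p_d(f(n))$. This product is countable in $V$. Every generic for it gives a real $y$ such that $c((y)_n)=f(n)$ for all $n$. Hence $f\in A$ if and only if the product forces that $y$ satisfies the code for $A^*$. We have found a formula $\chi$ such that for every $f\in\l^\omega$, for a cone of $d$,
\[
f\in A\iff L[T_d,p_d\circ f]\models\chi[T_d,p_d\circ f].
\]

Let $T=[d\mapsto T_d]$ and $p(\b)=[d\mapsto p_d(\b)]$, computed modulo the cone measure. Then $T,p\in\HOD_x$. The models $L[T_d,p_d\circ f]$ are uniformly wellordered, so \L o\'s's theorem holds for their ultraproduct. By $DC$ and countable completeness, the ultraproduct is $L[T,p\circ f]$. Thus $f\in A$ if and only if $L[T,p\circ f]\models\chi[T,p\circ f]$.

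By reflection, there is one $\eta$ such that $L_\eta[T,p\circ f]$ can be used in place of $L[T,p\circ f]$ for all $f\in\l^\omega$. The standard translation between the two forms of $\infty$-Borel codes (see \cite{IT}) replaces quantifiers over $L_\eta[T,p\circ f]$ by disjunctions over terms for its elements. It yields a sentence $\psi$ as required, definable from $T$, $p$ and $\eta$.
\end{proof}

\section{Regular cardinals below $\Theta$ satisfy $\k\rightarrow(\k)^\theta$ for countable $\theta$}

A \textit{pattern} is a nondecreasing sequence $\vec\k=(\k_i:i<\theta)$ of uncountable regular cardinals below $\Theta$, where $0<\theta<\omega_1$. Given a pattern, we write $K$ for its range and $\l$ for $\sup K$. Thus $\l$ is a cardinal below $\Theta$. A \textit{system} is a sequence $C=(C_\k:\k\in K)$ such that $C_\k$ is an $\omega$-club in $\k$ and $\min C_\k>\sup(K\cap\k)$. Inclusion between systems is coordinatewise. For $j\leq\theta$, let
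\[
[C]^j=\{f:j\rightarrow\Ord:\text{ for all }i<j,\ f(i)\in C_{\k_i}\text{ and }f(i)>\sup f[i]\}.
\]

The \textit{coordinates} of $f\in[C]^j$ are the ordinals $f(i)$ for $i<j$, and the ordinals $\sup f[i]$ for limit $i\leq j$. A \textit{$j$-condition} prescribes ordinal values for finitely many of these coordinates. A set $A$ is \textit{open on $[C]^j$} if every $f\in A\cap[C]^j$ satisfies a $j$-condition $p$ such that all members of $[C]^j$ satisfying $p$ are in $A$. This property is preserved when $C$ is shrunk.

We say that $\vec\k$ is \textit{tame} if for every real $x$ there is a system $C$ such that every $\OD_x$ set is open on $[C]^\theta$. We first show that openness gives homogeneity.

\begin{proposition}\label{tails}
Let $\vec\k$ be a pattern, $x$ a real and $J\subseteq\theta+1$. Suppose $C^0$ is a system such that for each $j\in J$, every $\OD_x$ set is open on $[C^0]^j$. Then there is a system $C\subseteq C^0$ such that for every $\OD_x$ set $R$ there is $\a_R<\l$ with the following property:
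\begin{quote}
if $k<j\in J$, $f,f'\in[C]^j$, $f\rest k=f'\rest k$ and $f(k),f'(k)>\a_R$, then $f\in R$ if and only if $f'\in R$.
\end{quote}
If $\d<\l$ and $\OD_x$ sets $(R_\xi:\xi<\d)$ are given in advance, we can arrange that $\a_{R_\xi}=\xi$.
\end{proposition}
\begin{proof}
Consider the pairs $(j,p)$ such that $j\in J$ and $p$ is a $j$-condition with values at most $\l$. There are at most $\l$ of them. For an $\OD_x$ set $R$, let $D_R$ be the set of those $(j,p)$ such that every member of $[C^0]^j$ satisfying $p$ is in $R$. The family of all the $D_R$ is wellorderable. By (B) we can list it, with repetitions allowed, as $(D^\xi:\xi<\l)$. We let $D^\xi=D_{R_\xi}$ for $\xi<\d$.

For each $j\in J$ and each finite list of coordinates we have a relation $E(\xi,\vec u)$. It says that $(j,p)\in D^\xi$, where $p$ assigns the values $\vec u$ to the listed coordinates. For $\k\in K$ and any relation $E$ on ordinals, put
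\[
(Q_\k E)(\vec a)\iff\{b<\k:E(\vec a,b)\}\in W_\k.
\]
Close the relations above under the operations $Q_\k$, under permuting arguments, and under fixing an argument at one of the ordinals $\l_i=\sup_{i'<i}\k_{i'}$, for limit $i\leq\theta$. The resulting family $\mathcal E$ is countable. Let $X_\k$ be the set of $b<\k$ such that
\[
E(\vec a,b)\iff(Q_\k E)(\vec a)
\]
for all $E\in\mathcal E$ and all tuples $\vec a$ of ordinals below $b$. By (A), $X_\k\in W_\k$. Choose an $\omega$-club $C_\k\subseteq C^0_\k\cap X_\k$ for each $\k\in K$.

Suppose $D_R=D^\xi$. We check that $\a_R=\xi$ works. Let $k,j,f,f'$ be as in the statement, with $f\in R$. By openness, $f$ satisfies some $p$ with $(j,p)\in D^\xi$. Let $p'$ be the condition on the same coordinates that is satisfied by $f'$. These coordinates are of three kinds.
\begin{enumerate}
\item Coordinates of $f\rest k$. They are the same for $f$ and $f'$, and are less than both $f(k)$ and $f'(k)$.
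\item Coordinates $\sup f[i]$, where $i>k$ and $\vec\k\rest i$ is not eventually constant. They equal $\l_i$ for both $f$ and $f'$, because $\min C_\k>\sup(K\cap\k)$ for each $\k\in K$.
\item The remaining coordinates. They are pairwise distinct, and their order is the same for $f$ and $f'$. List them as $v_0<\dots<v_{m-1}$ for $f$ and as $v'_0<\dots<v'_{m-1}$ for $f'$. Then $v_l\geq f(k)$ and $v'_l\geq f'(k)$. Since the $C_\k$ are $\omega$-closed, $v_l$ and $v'_l$ belong to the same set $C_{\k(l)}$.
\end{enumerate}
Let $\vec u$ list the coordinates of the first kind. There is $E\in\mathcal E$ such that $E(\xi,\vec u,\vec v)$ says $(j,p)\in D^\xi$ and $E(\xi,\vec u,\vec v\,')$ says $(j,p')\in D^\xi$. Eliminating the last argument $m$ times, we see that both statements are equivalent to
\[
(Q_{\k(0)}\cdots Q_{\k(m-1)}E)(\xi,\vec u).
\]
So $(j,p')\in D^\xi$, and therefore $f'\in R$. The converse is symmetric.
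\end{proof}

\begin{corollary}\label{homogeneous}
Suppose $\vec\k$ is tame, $\d<\k_0$ and $F:\prod_{i<\theta}\k_i\rightarrow\d$. Then $F$ is constant on $[C]^\theta$ for some system $C$. In particular, the sets $[C]^\theta$ generate an ultrafilter.
\end{corollary}
\begin{proof}
Let $F$ be $\OD_x$. Apply Proposition~\ref{tails} with $J=\{\theta\}$ and $R_\xi=F^{-1}\{\xi\}$. Remove the ordinals $\leq\d$ from $C_{\k_0}$, and take $k=0$.
\end{proof}

The limit step of the next proof is modeled on Prikry forcing and on Mathias's criterion for genericity (\cite{Mathias}), with infinite blocks in place of single ordinals.

\begin{theorem}\label{tame}
Assume $AD+V=L(\bR)$. Then every pattern is tame.
\end{theorem}
\begin{proof}
We use induction on the length $\theta$, for all patterns at once. Fix $\vec\k$ and a real $x$.

If $\theta=1$, every set is open. Suppose $\theta=j+1>1$. Take a system that works for $\vec\k\rest j$ and $x$, and extend it to $\k_j$ if necessary. If $A$ is $\OD_x$ and $f\in A\cap[C]^\theta$, then $\{s:s\cat\langle f(j)\rangle\in A\}$ is $\OD_x$, and hence open on $[C]^j$. Take a $j$-condition witnessing this at $f\rest j$, and add to it the value of $f(j)$. This shows that $A$ is open on $[C]^\theta$.

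From now on $\theta$ is a limit ordinal. Fix $0=\theta_0<\theta_1<\cdots$ cofinal in $\theta$, and write $f_n$ for $f\rest\theta_n$. Increasing $x$, we may assume that $\theta$ is countable in $L[x]$, and that $\vec\k$, $(\theta_n:n<\omega)$ and some surjection from $\bR$ onto $\l$ are $\OD_x$.

Each $\vec\k\rest\theta_n$ with $n>0$ is tame. Intersecting countably many systems, we get $C^0$ such that every $\OD_x$ set is open on every $[C^0]^{\theta_n}$. Let $C\subseteq C^0$ be given by Proposition~\ref{tails} for $J=\{\theta_n:n<\omega\}$.

A \textit{stem of level $n$} is a member of $\prod_{i<\theta_n}\k_i$. Let $Z$ be the set of all stems. The part of $\vec\k$ indexed by $[\theta_n,\theta_{n+1})$ is a pattern of length less than $\theta$. So Corollary~\ref{homogeneous} gives an ultrafilter on the blocks $t\in\prod_{\theta_n\leq i<\theta_{n+1}}\k_i$. When $s$ is a stem of level $n$, the quantifier in ``$\forall^*t\ (s\cat t\in R)$'' refers to this ultrafilter. The sequence of these ultrafilters is $\OD_x$.

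Suppose $R\subseteq Z$ is $\OD_x$, $f\in[C]^\theta$ and $f(\theta_n)>\a_R$. Both $\a_R$ and $\sup f[\theta_n]$ are less than $\k_{\theta_n}$. So almost every block $t$ starts above $\a_R$ and satisfies $f_n\cat t\in[C]^{\theta_{n+1}}$. By the choice of $C$,
\begin{equation}\label{step}
f_{n+1}\in R\iff\forall^*t\ (f_n\cat t\in R).
\end{equation}

Let $[C]_\g=\{f\in[C]^\theta:\sup f[\theta]=\g\}$. We define an ultrafilter $W$ on the possible values of $\g$ by cases.
\begin{enumerate}
\item[(I)] If $\vec\k$ is eventually constant, then $\l$ is regular and $\sup f[\theta]\in C_\l$ for all $f\in[C]^\theta$. Let $W=W_\l$.
\item[(II)] Otherwise $\sup f[\theta]=\l$ for all $f\in[C]^\theta$. Let $W$ be the principal ultrafilter on $\{\l\}$.
\end{enumerate}
``Almost all $\g$'' will refer to $W$. In both cases, for each $\a<\l$, almost all $\g$ are greater than $\a$.

Call $T\subseteq Z$ \textit{balanced} if for every stem $s$,
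\[
s\in T\iff\forall^*t\ (s\cat t\in T).
\]
The complement of a balanced set is balanced. Given balanced sets $(T_\iota:\iota<\eta)$, let $T^0=\bigcup_{\iota<\eta}T_\iota$, and for $\rho>0$ let
\[
T^\rho=\Big\{s\in Z:\forall^*t\ \Big(s\cat t\in\bigcup_{\rho'<\rho}T^{\rho'}\Big)\Big\}.
\]
These sets increase with $\rho$, and their eventual value $T$ is balanced. We call $T$ the \textit{join} of the $T_\iota$. Finally, for balanced $T$ let
\[
[T]_\g=\{f\in[C]_\g:f_n\in T\text{ for all sufficiently large }n\}.
\]

\begin{lemma}\label{balanced}
\begin{enumerate}
\item[(a)] Suppose $T$ is balanced and $\OD_x$. Then for almost all $\g$, the set $[T]_\g$ is open on $[C]^\theta$, and $[Z\setminus T]_\g=[C]_\g\setminus[T]_\g$.
\item[(b)] Suppose $(T_\iota:\iota<\eta)$ is an $\OD_x$ sequence of balanced sets with join $T$, and $(X_\iota:\iota<\eta)$ is any sequence of sets in $W$. Then for almost all $\g$,
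\[
[T]_\g\subseteq\bigcup\{[T_\iota]_\g:\iota<\eta\text{ and }\g\in X_\iota\}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\g>\a_T$ and $f\in[C]_\g$. Fix $n$ with $f(\theta_n)>\a_T$. By (\ref{step}) and balance, the truth value of $f_m\in T$ is the same for all $m\geq n$. This gives the assertion about complements.

If $f\in[T]_\g$, then $f_n\in T$. Take a $\theta_n$-condition witnessing at $f_n$ that $T$ is open on $[C]^{\theta_n}$, and add to it the values of $f(\theta_n)$ and $\sup f[\theta]$. Every $f'\in[C]^\theta$ satisfying the resulting condition lies in $[C]_\g$, and has $f'_n\in T$ and $f'(\theta_n)>\a_T$. So $f'\in[T]_\g$.

(b) For $s\in T^0$, let $r(s)$ be the least $\iota$ such that $s\in T_\iota$. For $s\in T\setminus T^0$, let $r(s)=\eta+\rho$, where $\rho$ is least such that $s\in T^\rho$. Let $R$ be the set of all $s\cat t$, with $t$ a single block, such that
\begin{center}
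$s\in T$, \ $s\cat t\in T$, \ $r(s\cat t)\leq r(s)$, \ and $r(s\cat t)<r(s)$ if $r(s)\geq\eta$.
\end{center}
Then $r$ and $R$ are $\OD_x$, and $\forall^*t\ (s\cat t\in R)$ holds for every $s\in T$.

Suppose $\g>\a_R$ and $f\in[T]_\g$. By (\ref{step}), $f_{n+1}\in R$ for all large $n$. So $r(f_n)$ is eventually constant, its eventual value $\iota$ is less than $\eta$, and $f\in[T_\iota]_\g$. It remains to ensure that $\g\in X_\iota$. This is automatic in case (II), so assume we are in case (I).

For $\b<\l$, let $I_\b$ be the set of $\iota<\eta$ such that $\iota=r(s)$ for some $n$ and some $s\in T\cap[C]^{\theta_n}$ with $\sup s[\theta_n]\leq\b$. Each fiber of $r$ is $\OD_x$, and hence open on each $[C]^{\theta_n}$. So each $\iota\in I_\b$ is determined by some $n$ together with a $\theta_n$-condition whose values are at most $\b$. It follows that $|I_\b|<\l$. By (A), almost all $\g$ satisfy
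\[
\g\in\bigcap_{\b<\g}\ \bigcap_{\iota\in I_\b}X_\iota.
\]
Take such a $\g>\a_R$, and let $f\in[T]_\g$. For large $n$ the eventual value $\iota$ is $r(f_n)$, and $\b=\sup f[\theta_n]$ is less than $\g$. Thus $\iota\in I_\b$ and $\g\in X_\iota$.
\end{proof}

We now assign a balanced set $T_\psi$ to each sentence $\psi\in\HOD_x$. Suppose $\psi$ is ``$\dot f(i)=\xi$''. A stem $s$ of length greater than $i$ is in $T_\psi$ if and only if $s(i)=\xi$, and balance then determines $T_\psi$ on the finitely many lower levels. Let $T_{\neg\psi}=Z\setminus T_\psi$. If $\psi=\bigvee_{\iota<\eta}\phi_\iota$, let $T_\psi$ be the join of the $T_{\phi_\iota}$. The assignment is definable from $x$ and ordinals. So $T_\psi$ is $\OD_x$, and in the last case so is the sequence $(T_{\phi_\iota}:\iota<\eta)$. Let
\[
\|\psi\|_\g=\{f\in[C]_\g:f\models\psi\}.
\]

Let $N$ be the ultrapower of $\HOD_x$ by $W$, formed using all functions in $V$. \L o\'s's theorem holds because $\HOD_x$ is definably wellordered. By $DC$, $N$ is wellfounded, and we take it to be transitive. Since $W$ is $\OD$, $N$ has a wellordering definable from $x$ and ordinals, and so $N\subseteq\HOD_x$. The ultrapower map fixes all countable ordinals. Therefore any sequence $\g\mapsto\psi_\g$ of sentences from $\HOD_x$ represents a sentence in $\HOD_x$.

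\begin{lemma}\label{reflection}
Suppose $\g\mapsto\psi_\g$ is a sequence of sentences from $\HOD_x$ representing $\psi$ in $N$. Then $\|\psi_\g\|_\g=[T_\psi]_\g$ for almost all $\g$.
\end{lemma}
\begin{proof}
We use induction on $\psi$. Suppose $\psi$ is ``$\dot f(i)=\xi$''. Then for almost all $\g$, $\psi_\g$ is ``$\dot f(i)=\xi_\g$'', where $\g\mapsto\xi_\g$ represents $\xi$. If $\xi<\l$, then $\xi_\g=\xi$ for almost all $\g$, and both sides equal $\{f\in[C]_\g:f(i)=\xi\}$. If $\xi\geq\l$, then $\xi_\g\geq\g$ for almost all $\g$, because the identity represents $\l$. In this case both sides are empty.

Negations are handled by Lemma~\ref{balanced}(a).

Suppose $\psi=\bigvee_{\iota<\eta}\phi_\iota$. We may assume that $\psi_\g=\bigvee_{\iota<\eta_\g}\phi_{\g,\iota}$ for all $\g$. The ordinals $\iota<\eta$ are those represented by functions $h$ with $h(\g)<\eta_\g$ for almost all $\g$. If $h$ represents $\iota$, then $\g\mapsto\phi_{\g,h(\g)}$ represents $\phi_\iota$. So by induction,
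\begin{equation}\label{ih}
\|\phi_{\g,h(\g)}\|_\g=[T_{\phi_\iota}]_\g\quad\text{for almost all }\g.
\end{equation}

Suppose that $\|\psi_\g\|_\g\not\subseteq[T_\psi]_\g$ for almost all $\g$. Let $h(\g)$ be least such that $\|\phi_{\g,h(\g)}\|_\g\not\subseteq[T_\psi]_\g$, and let $\iota$ be the ordinal represented by $h$. Since $T_{\phi_\iota}\subseteq T_\psi$, this contradicts (\ref{ih}). Hence $\|\psi_\g\|_\g\subseteq[T_\psi]_\g$ for almost all $\g$.

For the other inclusion, let
\[
X_\iota=\{\g:[T_{\phi_\iota}]_\g\subseteq\|\psi_\g\|_\g\}.
\]
By (\ref{ih}), $X_\iota\in W$ for each $\iota<\eta$. By Lemma~\ref{balanced}(b), $[T_\psi]_\g\subseteq\|\psi_\g\|_\g$ for almost all $\g$.
\end{proof}

To finish the proof of the theorem, let $X$ be the set of $\g$ such that $\|\psi\|_\g$ is open on $[C]^\theta$ for every sentence $\psi\in\HOD_x$. We claim that $X\in W$. If not, then for almost all $\g$ we can let $\psi_\g$ be the least counterexample in the wellordering of $\HOD_x$. Let $\psi$ be the sentence represented by $\g\mapsto\psi_\g$. By Lemmas~\ref{reflection} and~\ref{balanced}(a), for almost all $\g$ the set $\|\psi_\g\|_\g$ equals $[T_\psi]_\g$ and is open on $[C]^\theta$. This is a contradiction.

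In case (I), obtain $C'$ from $C$ by shrinking $C_\l$ to an $\omega$-club contained in $X$. In case (II), let $C'=C$. Either way, $\sup f[\theta]\in X$ for all $f\in[C']^\theta$. Let $A$ be $\OD_x$. By Proposition~\ref{sentences}, some sentence $\psi\in\HOD_x$ defines $A\cap\l^\theta$. Then
\[
A\cap[C']^\theta=\bigcup_{\g\in X}\big(\|\psi\|_\g\cap[C']^\theta\big),
\]
so $A$ is open on $[C']^\theta$.
\end{proof}

The partition relations now follow from Theorem~\ref{tame}, Corollary~\ref{homogeneous} and Proposition~\ref{choice}.

\begin{theorem}\label{main}
Assume $AD+V=L(\bR)$.
\begin{enumerate}
\item If $\k<\Theta$ is an uncountable regular cardinal, then $\k\rightarrow(\k)^\theta_\d$ for all $\theta<\omega_1$ and $\d<\k$.
\item Suppose $K$ is a nonempty countable set of uncountable regular cardinals below $\Theta$, $0<\theta_\k<\omega_1$ for $\k\in K$, and $\d<\min K$. Then for every $F:\prod_{\k\in K}[\k]^{\theta_\k}\rightarrow\d$ there are sets $H_\k\subseteq\k$ of size $\k$ such that $F$ is constant on $\prod_{\k\in K}[H_\k]^{\theta_\k}$.
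\item Suppose $\k$ is regular, $\omega_1<\k<\Theta$ and $\d<\k$. Then for every $F:[\k]^{<\omega_1}\rightarrow\d$ there is $H\subseteq\k$ of size $\k$ such that for each $\theta<\omega_1$, $F$ is constant on $[H]^\theta$.
\end{enumerate}
\end{theorem}
\begin{proof}
For an $\omega$-club $D\subseteq\k$, let $H(D)=\{\min(D\setminus(\a+1)):\a\in D\}$. This set has size $\k$, and every increasing sequence $f$ from it satisfies $f(i)>\sup f[i]$ for all $i$.

For (2), let $\vec\k$ be the pattern that lists $K$ in increasing order, with each $\k$ repeated $\theta_\k$ times. Its length $\theta$ is countable. By concatenating sequences, view $F$ as a function on a subset of $\prod_{i<\theta}\k_i$, and give it the value $0$ elsewhere. By Theorem~\ref{tame} and Corollary~\ref{homogeneous}, $F$ is constant on some $[C]^\theta$. The sets $H_\k=H(C_\k)$ are as required. Clause (1) is the case $K=\{\k\}$.

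For (3), let $\mathcal A_\theta$ be the set of $\omega$-clubs $D\subseteq\k$ such that $F$ is constant on the $\theta$-sequences $f$ from $D$ with $f(i)>\sup f[i]$ for all $i$. By Theorem~\ref{tame} and Corollary~\ref{homogeneous}, $\mathcal A_\theta$ is nonempty for each $\theta<\omega_1$. It is also closed under passing to smaller $\omega$-clubs. By Proposition~\ref{choice}, some $D$ belongs to every $\mathcal A_\theta$. Let $H=H(D)$.
\end{proof}

\section{A partition conjecture}

We have proved nothing about uncountable exponents. Martin and Paris showed that $\omega_2\rightarrow(\omega_2)^\theta_2$ holds for all $\theta<\omega_2$ and fails for $\theta=\omega_2$ (see \cite{JacksonWeak, Chan}). So the following is the most one could ask of all regular cardinals between $\omega_1$ and $\Theta$.

\begin{conjecture}
Assume $AD+V=L(\bR)$. If $\k$ is regular and $\omega_1<\k<\Theta$, then $\k\rightarrow(\k)^\theta_2$ for every $\theta<\omega_2$.
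\end{conjecture}

Proposition~\ref{choice} supplies the choice of clubs that the induction needs at $\theta=\omega_1$, but two obstacles remain. The proof of Proposition~\ref{sentences} requires $\theta$ to be countable. Also, the supremum of an increasing $\omega_1$-sequence has cofinality $\omega_1$, so one needs the analogue of (A) for that cofinality.

\begin{thebibliography}{99}

\bibitem{AHJ} A.~W. Apter, J.~M. Henle and S.~C. Jackson, The calculus of partition sequences, changing cofinalities, and a question of Woodin, \textit{Trans. Amer. Math. Soc.} 352 (2000).

\bibitem{AJL} A.~W. Apter, S.~C. Jackson and B.~L\"owe, Cofinality and measurability of the first three uncountable cardinals, \textit{Trans. Amer. Math. Soc.} 365 (2013).

\bibitem{Chan} W.~Chan, An introduction to combinatorics of determinacy, arXiv:1906.04344.

\bibitem{CJT} W.~Chan, S.~Jackson and N.~Trang, Almost everywhere behavior of functions according to partition measures, \textit{Forum Math. Sigma} 12 (2024).

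\bibitem{GS} G.~Goldberg and G.~Sargsyan, Measures in Nairian models, I, arXiv:2610.19088.

\bibitem{Hjorth} G.~Hjorth, A dichotomy for the definable universe, \textit{J. Symbolic Logic} 60 (1995).

\bibitem{IT} D.~Ikegami and N.~Trang, On supercompactness of $\omega_1$, arXiv:1904.01815.

\bibitem{Jackson} S.~Jackson, Structural consequences of AD, in \textit{Handbook of Set Theory}, Springer, 2010.

\bibitem{JacksonWeak} S.~Jackson, Regular cardinals without the weak partition property, in \textit{Wadge Degrees and Projective Ordinals: The Cabal Seminar, Volume II}, Cambridge University Press, 2012.

\bibitem{JKSW} S.~Jackson, R.~Ketchersid, F.~Schlutzenberg and W.~H. Woodin, Determinacy and J\'onsson cardinals in $L(\bR)$, \textit{J. Symbolic Logic} 79 (2014).

\bibitem{Kechris} A.~S. Kechris, The axiom of determinacy implies dependent choices in $L(\bR)$, \textit{J. Symbolic Logic} 49 (1984).

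\bibitem{KKMW} A.~S. Kechris, E.~M. Kleinberg, Y.~N. Moschovakis and W.~H. Woodin, The axiom of determinacy, strong partition properties and nonsingular measures, in \textit{Cabal Seminar 77--79}, Lecture Notes in Math. 839, Springer, 1981.

\bibitem{Kleinberg} E.~M. Kleinberg, \textit{Infinitary Combinatorics and the Axiom of Determinateness}, Lecture Notes in Math. 612, Springer, 1977.

\bibitem{Mathias} A.~R.~D. Mathias, On sequences generic in the sense of Prikry, \textit{J. Austral. Math. Soc.} 15 (1973).

\bibitem{Sargsyan} G.~Sargsyan, An inner model theoretic proof of Becker's theorem, \textit{Arch. Math. Logic} 58 (2019); arXiv version, October 2021.

\bibitem{Steel} J.~R. Steel, An outline of inner model theory, in \textit{Handbook of Set Theory}, Springer, 2010.

\end{thebibliography}
\end{document}
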